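# The Ising plus state is Bernoulli over every countably infinite group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the plus state of the ferromagnetic Ising model over any countably infinite group is isomorphic to a Bernoulli shift, at every positive temperature. When the Gibbs measure is unique, the isomorphism and its inverse can be taken finitary. In particular, the zero-field Ising model on $\mathbb Z^d$ is finitarily isomorphic to an i.i.d. process exactly when $\beta\le\beta_c$. The method also covers random-cluster measures and Markov random fields in Dobrushin's regime.

## 1. Introduction

Let $\Gamma$ be a countably infinite group. Call a $\Gamma$-invariant random field *Bernoulli* if it is measurably isomorphic to a finite-valued i.i.d. process. Call it *finitarily Bernoulli* if the isomorphism can be chosen so that, in both directions, each output symbol is almost surely determined by finitely many input symbols.

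### Previous results

Over $\mathbb Z$, mixing finite-state Markov chains are Bernoulli (Friedman–Ornstein [FO]) and finitarily Bernoulli (Keane–Smorodinsky [KS]). We address two problems about extending these theorems.

**Is the Ising model Bernoulli over a non-amenable group?** Over amenable groups the plus state is Bernoulli, by Ornstein–Weiss and Adams [A]. So are the free and wired random-cluster measures, by Häggström–Jonasson–Lyons [HJL]. On general Cayley graphs these measures are known to be factors of i.i.d. processes [HJL]. But factors of Bernoulli shifts need not be Bernoulli over non-amenable groups (Popa [P]).

Under strong spatial mixing, the entropy of Gibbs measures was computed by Alpeev [Al] and Austin–Podder [AP]. Mixing Markov chains over free groups have Bernoulli factors [B2, Theorem 7.7], but some are not Bernoulli. Bowen [B1] calls their classification a major open problem. To my knowledge, the nearest-neighbour Ising model on a non-abelian free group was not known to be Bernoulli for any $\beta>0$.

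**Is the Ising model on $\mathbb Z^d$, $d\ge2$, finitarily Bernoulli?** Van den Berg and Steif [BS] showed that the plus state is a finitary *factor* of an i.i.d. process exactly when the Gibbs measure is unique; see [HS, S2] for other models. The strongest result I know is due to Meyerovitch and Spinka [MS]. Over an amenable group, a finitary factor of i.i.d. becomes finitarily Bernoulli after it is joined with a suitable process of arbitrarily small entropy. That extra process cannot be dropped in general (Gabor [Ga]).

### New results

**Theorem 1.** *Consider the ferromagnetic Ising model on $\Gamma$ with invariant finite-range couplings, any $\beta<\infty$ and any constant external field.*

*(a) The plus and minus states are Bernoulli.*

*(b) If they coincide, they are finitarily Bernoulli.*

*Both statements also hold for the wired and free random-cluster measures on a Cayley graph of a finitely generated $\Gamma$, with $0<p<1$ and cluster weight $w\ge1$.*

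Here the Cayley graph has one edge $(g,i)$ joining $g$ to $gs_i$ for each $g\in\Gamma$ and each generator $s_i\ne e$.

**Theorem 2.** *Let $X$ be an invariant finite-range Markov random field with full support in $S^\Gamma$, where $S$ is finite. Suppose there is a summable $\rho:\Gamma\to[0,\infty)$ such that*
$$\big\|\mathbb P(X_v\in\cdot\mid X_\Delta=x)-\mathbb P(X_v\in\cdot\mid X_\Delta=x')\big\|_{TV}\le\sum_{u\in\Delta:\,x_u\ne x'_u}\rho(v^{-1}u)\tag{1}$$
*for all finite $\Delta\not\ni v$ and all $x,x'\in S^\Delta$. Then $X$ is finitarily Bernoulli.*

Dobrushin's condition implies (1), by his comparison theorem [Ge, Theorem 8.20], with $\rho(g)=\sum_n(C^n)_{e,g}$ for the interdependence matrix $C$. On $\mathbb Z^d$, exponential strong spatial mixing for all finite volumes also implies (1).

**Corollary 3.**

1. *On $\mathbb Z^d$, $d\ge 2$, the zero-field nearest-neighbour plus state is finitarily Bernoulli if and only if $\beta\le\beta_c$.*
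2. *On the free group of rank $r$, if $(2r-1)\tanh\beta\le1$, the zero-field nearest-neighbour Ising model is finitarily isomorphic to an i.i.d. process of entropy $rH\big(\frac{1-\tanh\beta}2\big)-(r-1)\log2$, where $H$ is binary entropy.*
3. *If $\Gamma$ is sofic, the processes in Theorems 1 and 2 are classified up to isomorphism by sofic entropy.*

*Proof.* Item 1 uses uniqueness for $\beta\le\beta_c$ (see [ADS]) and, for the converse, [BS]. In item 2 the Gibbs measure is unique [Ge, Chapter 12]. The stated number is its $f$-invariant, which for a Bernoulli shift is the base entropy [B1]. For item 3, the sofic entropy of a Bernoulli shift is its base entropy [B1], and Bernoulli shifts of equal base entropy are isomorphic [Se]. ∎

We do not classify all mixing Markov chains over free groups. In particular, we say nothing about the free-boundary Ising state outside the uniqueness regime.

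### Method

We start from the key idea of Spinka's proof that finitely dependent processes are finitary [S1]. An auxiliary i.i.d. process of tiny entropy schedules the sampling into rounds of conditionally independent choices. Randomness is pooled along a $\mathbb Z$-ordering of the sites, so each round costs only its conditional entropy.

Spinka's rounds use growing finite cells, which require amenability. Ours ask questions about single-site *innovations*, the uniform variables that drive sequential sampling in a random order. The innovations are independent, and they are also conditionally independent given the sampled field $X$.

The full record of answers can therefore be read in two ways. Built from scratch, it is a Bernoulli shift. Built on top of $X$, it is $X$ times a Bernoulli shift of tiny entropy. A marker argument then extracts all the auxiliary randomness from $X$ itself.

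We borrow several other ideas. Applying a $\mathbb Z$-isomorphism line by line goes back to Stepin, Bowen [B3] and Seward [Se]. Monotone sandwiching is used in [BS, HJL], random orders in [Al, AP, HS], and a continuous-time form of innovations in [NSZ]. Markers go back to Keane and Smorodinsky.

## 2. Conventions

The set of sites is $\mathbb V=\Gamma\times I$, with $I$ finite and $\Gamma$ acting on the left. The set $I$ is a single point except for the random-cluster model. Put $\mathbb V_e=\{e\}\times I$. Fields on $\mathbb V$ are viewed as fields on $\Gamma$ by grouping sites.

A *process* is an invariant random field whose alphabet is a countable product of countable discrete sets. Numbers in $[0,1]$ are stored as binary digits. Processes on a common probability space are always jointly invariant. The product $A\times B$ is the independent joining. For a random set $D$, the field $X|D$ is $X$ with blanks outside $D$.

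A random variable is a *finitary function* of $A$ if it equals $\varphi(A)$ almost surely, where the restriction of $\varphi$ to some conull set is continuous. For finite alphabets this is the usual notion. An event is finitary if its indicator is. Compositions and countable tuples of finitary functions are finitary.

Two processes on one space are *equivalent* if each is a finitary function of the other. We write $A\cong B$ if some invariant coupling makes them equivalent. An isomorphism is *over $C$* if it fixes a common component $C$.

We will use the following consequence of continuity.

**(C)** If $F$ is a finite-valued finitary function of $A$ and $\delta>0$, there is a function $G$ of finitely many coordinates of $A$ such that $G\in\{F,*\}$ almost surely and $\mathbb P(G=*)\le\delta$.

Indeed, let $G$ report $F$ when the first $n$ coordinates determine it on the conull set, and take $n$ large.

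A *base* is an ergodic process with non-atomic law. The symbol $B_t$ denotes any finite-valued i.i.d. process with single-site entropy $t\ge0$. Since i.i.d. processes are mixing, the product of a base with an i.i.d. process is a base.

The main external input is this special case of a relative Keane–Smorodinsky theorem.

**Theorem MS** ([MS, Theorem 3.2]). *Let $M$ be a countable-valued aperiodic ergodic $\mathbb Z$-process. Let $R$ and $R'$ be countable-valued processes, each jointly stationary with $M$. Suppose that, given $M$, the $R_j$ are independent and the law of $R_j$ is a fixed function of $M_j$, and likewise for $R'$. If $H(R_0\mid M)=H(R'_0\mid M)<\infty$, then $(M,R)\cong(M,R')$ over $M$.*

## 3. Conditionally independent extensions

**Lemma 4.** *Let $A$ be a base.*

*(i) Every finitary event can be split into finitary events of any prescribed probabilities with the correct sum.*

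*(ii) There is a permutation $\pi$ of $\Gamma$, depending equivariantly on $A$, with the following properties. All its orbits are infinite, $\pi(e)$ and $\pi^{-1}(e)$ are finitary, and $TA=\pi(e)^{-1}A$ is an ergodic invertible measure-preserving map.*

*Proof.* (i) Order configurations lexicographically by their countably many coordinates. For a finitary event $E$, put $\varphi(a)=\mathbb P(E\cap\{A<a\})$. Since there are no atoms, $\varphi$ is continuous, and given $E$ the variable $\varphi(A)$ is uniform on $[0,\mathbb P(E)]$. Cut this interval into pieces.

(ii) Identify an event $E$ with the random set $\{g:g^{-1}A\in E\}$. We first show that disjoint finitary events $E,E'$ of equal probability admit a finitary equivariant perfect matching.

Enumerate $\Gamma=\{g_1,g_2,\dots\}$. In round $j$, match each unmatched $g\in E$ to $gg_j$ if the latter is an unmatched element of $E'$. The two unmatched sets always have equal density. If this density were positive at the end, ergodicity would give an unmatched pair $g\in E$, $gg_j\in E'$. That pair would have been matched in round $j$.

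Now let $C_1,C_2,\dots$ list every cylinder event infinitely often. We build finitary equivariant partitions of $\Gamma$ into ordered lists of length $n!$, starting from singletons.

At stage $n$, let $E$ be the event that $e$ is first in its current list. On $E$, let $f$ be the fraction of that list lying in $C_n$. By (i), split $E$ into finitary events $E_1,\dots,E_n$ of equal probability with $\max_{E_i}f\le\min_{E_{i+1}}f$. Match $E_i$ to $E_{i+1}$ for each $i<n$, and concatenate the corresponding $n$ lists. In every new list, the fraction lying in $C_n$ belongs to the deterministic interval
$$\Big[\tfrac1n\sum_i\min_{E_i}f,\ \ \tfrac1n\sum_i\max_{E_i}f\Big],$$
whose length is at most $1/n$.

The probability that $e$ is an endpoint after stage $n$ is at most $2/n!$. So every element eventually has a successor and a predecessor, and these never change. Let $\pi$ be the successor map.

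The map $T$ is invertible and is given piecewise by group elements, so it preserves measure. Each orbit of $\pi$ is a concatenation of stage-$n$ lists. Hence the limiting Birkhoff average of each cylinder lies in arbitrarily short deterministic intervals. It is therefore constant, and $T$ is ergodic. ∎

By (i), every base has a finitary factor $N=(N_g)$ that takes every value in $\{1,2,\dots\}$ with positive probability.

**Lemma 5.** *Let $A$ be a base and $L$ a countable-valued finitary factor of $A$. Let $R$ be a countable-valued process. Suppose that, given $A$, the $R_g$ are independent and the law of $R_g$ is a fixed function of $L_g$. If $t=H(R_e\mid A)<\infty$, then $(A,R)\cong A\times B_t$ over $A$.*

*Proof.* Take $\pi$ from Lemma 4. The $\mathbb Z$-process $M_j=(L,N)_{\pi^j(e)}$ is ergodic. It takes infinitely many values, so it is aperiodic. Theorem MS gives a finitary isomorphism over $M$ that turns $(R_{\pi^j(e)})_j$ into an i.i.d. sequence, independent of $M$, with the single-site law of $B_t$.

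Apply this map on every orbit of $\pi$. It commutes with the shift, so no origin needs to be chosen, and the resulting map is $\Gamma$-equivariant. Given $A$, different orbits carry independent inputs, and the conditional law of each input depends only on $M$ along that orbit. So the output is i.i.d. given $A$. The map and its inverse are finitary because $\pi^{\pm1}$, $L$ and $N$ are. ∎

In particular, over a base all choices of $B_t$ are interchangeable.

**Lemma 6.** *Let $A_0$ be a base, $A_j=(A_{j-1},G^j)$, and $A_\infty=(A_0,G^1,G^2,\dots)$. Suppose that*
$$A_j\times B_{s_j}\cong A_{j-1}\times B_{s_j+t_j}\quad\text{over }A_{j-1}$$
*for all $j\ge1$, where $s_j,t_j\ge0$ have finite sums $s,t$. Then $A_\infty\times B_s\cong A_0\times B_{s+t}$ over $A_0$.*

*Proof.* We first show that, for any base $A$ and any summable sequence $(r_j)$ with sum $r$,
$$A\times\prod_jB_{r_j}\cong A\times B_r\quad\text{over }A.\tag{2}$$
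Choose finitely supported laws $\nu_j$ with $\mathbb P(N_e=j)H(\nu_j)=r_j$. By Lemma 5, recode $B_{r_j}$ over $A$ as independent $\nu_j$-samples placed on $\{g:N_g=j\}$. These sets partition $\Gamma$ in a finitary way, so the samples for all $j$ merge into one countable-valued process. Its conditional entropy is $r$, and Lemma 5 applied once more gives (2).

Next, each $A_j$ is a factor of $A_{j-1}\times B_{s_j+t_j}$ and extends $A_0$, so it is a base. Hence $A_\infty$ is a base too.

Take copies $Z_j$ of $B_{s_j}$, independent of each other and of $A_\infty$. Let $(A_{j-1},Z_j')$ be the image of $(A_j,Z_j)$ under the given isomorphism. Then $Z'_j$ is independent of $(A_{j-1},Z_1,\dots,Z_{j-1})$. By induction, $(A_j,Z_1,\dots,Z_j)$ is equivalent to $(A_0,Z'_1,\dots,Z'_j)$, whose components are independent. Thus
$$A_\infty\times\prod_jB_{s_j}\cong A_0\times\prod_jB_{s_j+t_j}\quad\text{over }A_0.$$
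Apply (2) on both sides. ∎

For a law $\lambda$ on $\{0,\dots,q-1\}$, define the quantile map
$$Q(\lambda,u)=\min\{a:\lambda(\{0,\dots,a\})>u\},\qquad u\in[0,1).$$
It sends Lebesgue measure to $\lambda$, and its level sets are intervals. It is increasing in $\lambda$ for the stochastic order $\preceq$.

Lemma 5 requires locally constant conditional laws. The next lemma allows continuously varying laws, at an arbitrarily small cost.

**Lemma 7.** *Let $A$ be a base and $R$ a finite-valued process. Suppose that, given $A$, the $R_g$ are independent with laws $\lambda_g$ that are finitary functions of $A$. Put $t=H(R_e\mid A)$. Then $(A,R)\times B_s\cong A\times B_{s+t}$ over $A$, for every $s>0$.*

*Proof.* Realize $R_g=Q(\lambda_g,U_g)$, with $U$ i.i.d. uniform and independent of $A$. In particular, $(A,R)$ is a base. Let $V_g\in[0,1]$ be the relative position of $U_g$ within its level interval. Then $V$ is i.i.d. uniform and independent of $(A,R)$. The variables $(A,U_e)$ and $(A,R_e,V_e)$ are finitary functions of each other.

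Put $G^0=R_e$. Using (C), successively choose finite-valued variables $G^k$, $k\geq1$, such that:

- $G^k$ equals either $(G^0,\dots,G^{k-1})$ or $*$;
- for odd $k$, $G^k$ depends on finitely many coordinates of $(A,U_e)$;
- for even $k$, $G^k$ depends on finitely many coordinates of $(A,R_e,V_e)$;
- $\mathbb P(G^k=*)\le2^{-k}$ and $H(\mathbf 1_{G^k=*})\le s2^{-k}$.

Translate these variables to obtain processes. Each $G^k$ is almost surely revealed by a later variable of either parity. Hence $(A,G^1,G^3,\dots)$ and $(A,R,G^2,G^4,\dots)$ are equivalent. By the chain rule,
$$s':=H\big((G^k_e)_{k\ge1}\mid A,R_e\big)\le s .$$

Adjoin the odd processes to $A$ one at a time. At each step the new variables are conditionally independent across $g$. The conditional law at $g$ depends only on finitely many coordinates of $A$ and on the earlier odd variables at $g$. So Lemma 5 applies at every step. The conditional entropies sum to $t+s'$, and Lemma 6 with all $s_j=0$ gives
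$$(A,G^1,G^3,\dots)\cong A\times B_{t+s'}.$$
The same argument, started from $(A,R)$, gives
$$(A,R,G^2,G^4,\dots)\cong(A,R)\times B_{s'}.$$
Both isomorphisms are over $A$. Multiply by $B_{s-s'}$ to finish. ∎

From now on the spin set is $S=\{0,\dots,q-1\}$, with $q\ge2$. Let $U$ be a $[0,1]$-valued field on $\mathbb V$. A *query* based on a process $A$ assigns to each site $v$ two laws $\lambda_v^\pm$ on $S$, as equivariant finitary functions of $A$. Its *answer* is the field
$$G_v=\big(Q(\lambda^-_v,U_v),\,Q(\lambda^+_v,U_v)\big).$$
We leave a site unasked by taking both laws to be the point mass at $0$.

**Lemma 8.** *Let $A_0$ be a base. Suppose that, given $A_0$, the $U_v$ are independent and uniform on non-degenerate intervals whose endpoints are finitary functions of $A_0$. Let $G^j$ answer a query based on $A_{j-1}$, and put $A_j=(A_{j-1},G^j)$. If*
$$t=\sum_jH(G^j_{\mathbb V_e}\mid A_{j-1})<\infty,$$
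*then $A_\infty\times B_s\cong A_0\times B_{s+t}$ for every $s>0$.*

*Proof.* Given $A_{j-1}$, learning $G^j$ restricts each $U_v$ separately to a subinterval. By induction, given $A_j$ the $U_v$ are independent and uniform on intervals of almost surely positive length, with endpoints finitary in $A_j$. So the next answers are conditionally independent. Their probabilities are ratios of interval lengths, and hence finitary. Apply Lemma 7 with $s2^{-j}$ at step $j$, and then Lemma 6. ∎

We call $t$ the *cost* of the queries over $A_0$.

## 4. Innovations and an isomorphism criterion

Let $X$ be an $S$-valued process on $\mathbb V$. Let $Y$ be a non-constant binary i.i.d. process on $\Gamma$, independent of $X$. Its entropy may be as small as we like.

### The schedule

The sequences $\tau_g=(Y_{gg_1},Y_{gg_2},\dots)$ are almost surely distinct. Order $\mathbb V$ lexicographically by the labels $(i,\tau_g)$ of the sites $(g,i)$. Comparing two sites is a finitary operation.

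Let $c_k(v)\in\{1,\dots,|I|2^k\}$ be the rank of the label of $v$ when $\tau_g$ is truncated to $k$ digits. If $u<v$, then $c_k(u)\le c_k(v)$, with strict inequality for all large $k$.

Let $K\ni e$ be finite and symmetric. A subset of $\Gamma$ is *$K$-separated* if $g^{-1}g'\notin K$ for all distinct $g,g'$ in it.

**(Col)** There is a partition of $\Gamma$ into $|K|$ sets, each $K$-separated, which is a finitary factor of $Y$.

To see this, give $g$ the shortest prefix of $\tau_g$ shared by no other element of $gK$. Distinct $g,g'$ with $g^{-1}g'\in K$ receive different words. Enumerate all finite words, and colour $\Gamma$ greedily with $|K|$ colours in that order.

### Innovations

Let $D_0\subset\mathbb V$ be a finitary factor of $Y$. Put $A=(Y,X|D_0)$, and assume that $A$ is a base. Let $D_1\subset\mathbb V\setminus D_0$ be a finitary factor of $A$, and put $A'=(A,X|D_1)$. For $v\in D_1$ define
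$$\Delta_v=D_0\cup\{u\in D_1:u<v\},\qquad m_v=\mathbb P\big(X_v\in\cdot\ \big|\ A,\,X|\Delta_v\big).$$
Using fresh independent randomness, let $U_v$ be uniform on the interval $\{u:Q(m_v,u)=X_v\}$. For $v\notin D_1$, let $U_v$ be uniform on $[0,1]$. We have:

**(U1)** Given $A'$, the $U_v$ are independent and uniform on these intervals.

**(U2)** Given $A$, the $U_v$ are independent and uniform on $[0,1]$.

The first statement is the definition. For the second, take $v_1<\dots<v_n$ in $D_1$. The variables $U_{v_1},\dots,U_{v_{n-1}}$ are functions of $A$, of $X|\Delta_{v_n}$, and of their own fresh randomness. Given all of this, $X_{v_n}$ has law $m_{v_n}$, so $U_{v_n}$ is uniform on $[0,1]$.

We also need a way to estimate $m_v$. For finite $\Lambda\ni v$ and $\Delta\subset\Lambda\setminus\{v\}$, put
$$p_{\Lambda,\Delta}(v)=\mathbb P(X_v\in\cdot\mid X_{\Lambda^c\cup\Delta}).$$
On the event $E=\{v\in D_1,\ \Delta_v\cap\Lambda=\Delta\}$ we have
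$$m_v=\mathbb E\big[p_{\Lambda,\Delta}(v)\ \big|\ A,\,X|\Delta_v\big].\tag{3}$$
Indeed, $E$ forces $D_0\cap\Lambda\subset\Delta$. This is a condition on $Y$, and under it $A$ is determined by $(Y,X_{\Lambda^c\cup\Delta})$. So that pair determines whether $E$ occurs, and on $E$ it determines $(A,X|\Delta_v)$. Since $Y$ is independent of $X$, the tower property gives (3).

### The criterion

A *scheme* is a finite sequence of queries, each based on $A$ and the scheme's earlier answers. Each $v\in D_1$ is asked only in round $c(v)$, where $c$ is a finitary factor of $A$. Other sites are never asked. The *output* $\xi_v=(\xi^-_v,\xi^+_v)$ is the answer at $v$ in round $c(v)$. Outside $D_1$ we set $c(v)=0$ and $\xi_v=(0,0)$.

Write $A'\rhd A$ if $A'$ is a base and, for every $\varepsilon>0$, there are $s\le\varepsilon$ and $t<\infty$ such that $A'\times B_s$ is isomorphic to $A\times B_t$. This relation has a measurable version and a finitary version. Both are transitive.

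**Proposition 9.** *Suppose there are schemes with outputs $\xi^k$ such that*
$$\mathbb P\big(v\in D_1,\ \xi^k_v\ne(X_v,X_v)\big)\to0\quad\text{for every }v.$$
*Then $A'\rhd A$ measurably. If, in addition, $\xi^{k,-}\le X\le\xi^{k,+}$ on $D_1$ and $m$ is a finitary function of $A'$, then $A'\rhd A$ finitarily.*

*Proof.* Put $\zeta_v=(X_v,X_v)$ on $D_1$ and $\zeta_v=(0,0)$ elsewhere. By Fano's inequality we may pass to a subsequence along which $\xi^k\to\zeta$ pointwise almost surely and
$$\sum_k\sum_{v\in\mathbb V_e}\big[H(\xi_v^k\mid\zeta_v)+H(\zeta_v\mid\xi^k_v)\big]\le\varepsilon/2.\tag{4}$$
Run these schemes one after another, and let $\Xi$ be the record of all answers.

Then $A'$ is a function of $(A,\Xi)$, and hence of $(A,U)$. By (U2), $A'$ is a base. Under the additional hypotheses, $A'$ is a finitary function of $(A,\Xi)$: to find $X_v$, wait until $\xi_v^{k,-}=\xi_v^{k,+}$.

We next bound the cost of one scheme. Suppose that $A$ and some variable $\chi_v$ are known before it starts. Its answer $G^j_v$ in round $j$ is constant unless $c(v)=j$. So the contribution of $v$ to the cost is at most
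$$\sum_jH(G^j_v\mid c(v),\chi_v)=H(\xi_v\mid c(v),\chi_v)\le H(\xi_v\mid\chi_v).\tag{5}$$

*First reading.* Start from $A$ and use (U2). The first scheme has finite cost. For scheme $k\ge2$ take $\chi_v=\xi_v^{k-1}$. Since
$$H(\xi^k_v\mid\xi_v^{k-1})\le H(\xi_v^k\mid\zeta_v)+H(\zeta_v\mid\xi_v^{k-1}),$$
the total cost $t$ is finite by (4) and (5). Lemma 8 gives
$$(A,\Xi)\times B_{\varepsilon/2}\cong A\times B_{\varepsilon/2+t}.\tag{6}$$

*Second reading.* Put $\hat A=A'$ in the finitary case and $\hat A=(A',m)$ in the measurable case. In both cases $\hat A$ is a function of $A'$, and the intervals in (U1) have endpoints finitary in $\hat A$. Run the same queries starting from $\hat A$, and take $\chi_v=\zeta_v$. By (4) and (5), the total cost $t'$ is at most $\varepsilon/2$. Lemma 8 gives
$$(\hat A,\Xi)\times B_{\varepsilon/2}\cong\hat A\times B_{\varepsilon/2+t'}.\tag{7}$$

The processes $(A,\Xi)$ and $(\hat A,\Xi)$ are functions of each other, and finitarily so in the finitary case. Comparing (6) and (7) proves the proposition. ∎

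## 5. Constructing the schemes

We keep the notation of Section 4. Choose finite sets $\Gamma_k\uparrow\Gamma$ containing $e$. For $v=(g,i)$, put $\Lambda_k(v)=g\Gamma_k\times I$.

Scheme $k$ asks $v\in D_1$ in round $c_k(v)$. At that time we form two configurations $x^\pm$ on $\Delta_v\cap\Lambda_k(v)$:
$$(x_u^-,x_u^+)=\begin{cases}(X_u,X_u)&u\in D_0,\\ (\xi^{k,-}_u,\xi^{k,+}_u)&u\in D_1,\ c_k(u)<c_k(v),\\ (0,q-1)&u\in D_1,\ c_k(u)=c_k(v).\end{cases}$$
The laws $\lambda_v^\pm$ of the query will be computed from $x^\pm$. By (U2), $U_v$ is uniform given $A$ and the scheme's answers from earlier rounds.

### 5.1. Monotone systems

Suppose we have an equivariant family of strictly positive laws $\mu^\pm_\Lambda$ on $S^\Lambda$, for finite $\Lambda\subset\mathbb V$. For $v\in\Lambda\setminus\Delta$, let $\gamma^\pm_\Lambda(v\mid\Delta,x)$ be the law of the spin at $v$ under $\mu_\Lambda^\pm$, conditioned to agree with $x$ on $\Delta\cap\Lambda$. Call the family *monotone* if:

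**(M1)** $\gamma^\pm_\Lambda(v\mid\Delta,x)$ is stochastically increasing in $x$.

**(M2)** For $\Lambda\subset\Lambda'$ and the same $v,\Delta,x$, we have $\gamma^-_\Lambda\preceq\gamma^-_{\Lambda'}\preceq\gamma^+_{\Lambda'}\preceq\gamma^+_\Lambda$.

Ising measures with minus and plus boundary conditions are monotone. So are free and wired random-cluster measures with $w\ge1$. These are standard consequences of Holley's inequality and the domain Markov property [GHM].

Revealing sites one at a time shows that the marginals of $\mu_\Lambda^+$ decrease as $\Lambda$ grows, and those of $\mu^-_\Lambda$ increase. Call the limits $\mu^+$ and $\mu^-$.

**Proposition 10.** *If $X$ has law $\mu^+$, then $A'\rhd A$ measurably. If $\mu^+=\mu^-$, then $A'\rhd A$ finitarily.*

*Proof.* **Step 1: the sandwich.** Fix $\Delta\subset\Lambda\setminus\{v\}$. Apply (M2) with conditioning set $\Delta\cup\Delta'$, where $\Delta'\subset\Lambda^c$ is finite. Let $\Lambda'\uparrow\mathbb V$, and then let $\Delta'\uparrow\Lambda^c$. By martingale convergence,
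$$\gamma_\Lambda^-(v\mid\Delta,X)\preceq p_{\Lambda,\Delta}(v)\preceq\gamma^+_\Lambda(v\mid\Delta,X).\tag{8}$$
By (3), it follows that for $v\in D_1\cap\Lambda$,
$$\gamma_\Lambda^-(v\mid\Delta_v,X)\preceq m_v\preceq\gamma^+_\Lambda(v\mid\Delta_v,X).\tag{9}$$

Define scheme $k$ by
$$\lambda^\pm_v=\gamma^\pm_{\Lambda_k(v)}(v\mid\Delta_v,x^\pm).$$
Since $X_v=Q(m_v,U_v)$, induction on the round, using (M1) and (9), gives $\xi^{k,-}\le X\le\xi^{k,+}$ on $D_1$.

**Step 2: the upper output converges.** Fix $v$ and a finite $\Lambda\ni v$. Put $\eta=X$ on $D_0\cap\Lambda$. For $u\in D_1\cap\Lambda$, in increasing order, put
$$\eta_u=Q\big(\gamma^+_\Lambda(u\mid\Delta_u,\eta),U_u\big).$$
Almost surely, for all large $k$, the map $c_k$ is injective on $\Lambda$ and $\Lambda\subset\Lambda_k(u)$ for all $u\in\Lambda$. For such $k$, induction using (M1) and (M2) gives $\xi^{k,+}\le\eta$ on $D_1\cap\Lambda$.

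By (U2), given $A$, the field $\eta$ is a sequential sample of the spins in $D_1\cap\Lambda$ under $\mu^+_\Lambda$ conditioned on $X_{D_0\cap\Lambda}$. For $v\notin D_0$, let $\phi$ be the mean of $\gamma^+_\Lambda(v\mid D_0,X)$. Then $\mathbb E[\eta_v\mid A]=\phi$ on $\{v\in D_1\}$. Averaging (8) shows that $\phi\ge\mathbb E[X_v\mid A]$ on $\{v\notin D_0\}$. Therefore
$$\begin{aligned}\limsup_k\mathbb E\big[(\xi_v^{k,+}-X_v)\mathbf 1_{v\in D_1}\big]&\le\mathbb E\big[(\phi-X_v)\mathbf 1_{v\notin D_0}\big]\\&\le\int\sigma_v\,d\mu^+_\Lambda(\sigma)-\mathbb EX_v.\end{aligned}$$
For the last inequality, condition on $Y$. Then $\phi$ is a fixed increasing function of $X_\Lambda$, and the law of $X_\Lambda$ is dominated by $\mu^+_\Lambda$.

The final bound tends to $0$ as $\Lambda\uparrow\mathbb V$. Hence $\mathbb P(v\in D_1,\ \xi^{k,+}_v\ne X_v)\to0$.

The recursion for $\xi^{k,+}$ does not involve $\xi^{k,-}$. So $(\xi^{k,+},\xi^{k,+})$ is itself the output of a scheme, and Proposition 9 gives the measurable statement.

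**Step 3: the case $\mu^+=\mu^-$.** The symmetric argument shows that $\xi^{k,-}$ also converges to $X$. It remains to prove that $m$ is finitary in $A'$.

The two bounds in (9) with $\Lambda=\Lambda_k(v)$ are finitary functions of $A'$. They are monotone in $k$, and they lie between $\lambda_v^-$ and $\lambda_v^+$. So the expected difference of their means on $\{v\in D_1\}$ is at most
$$\mathbb E\big[(\xi_v^{k,+}-\xi_v^{k,-})\mathbf 1_{v\in D_1}\big]\to0.$$
Both bounds therefore converge almost surely to $m_v$. Each value of the distribution function of $m_v$ is thus both a supremum and an infimum of countably many finitary functions. It is then lower and upper semicontinuous on a conull set, and hence finitary. Proposition 9 applies. ∎

### 5.2. Summable influences

Let $X$ be as in Theorem 2. Fix a finite symmetric set $K'\ni e$ with $\sum_{g\notin K'}\rho(g)\le1/(4q)$.

**Proposition 11.** *If $D_1$ is $K'$-separated, or is a finitary factor of $Y$ alone, then $A'\rhd A$ finitarily.*

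*Proof.* The second case follows from the first. Use (Col) to split $D_1$ into finitely many $K'$-separated finitary factors of $Y$, and add them to $D_0$ one at a time. So assume that $D_1$ is $K'$-separated.

For $v\in D_1$, let $\gamma_k(x)$ be the conditional law $\mathbb P(X_v\in\cdot\mid X_\Delta=x_\Delta)$, evaluated at the set $\Delta=\Delta_v\cap\Lambda_k(v)$. Put $r_k=\sum_{g\notin\Gamma_k}\rho(g)$. By (1), averaging and martingale convergence, $p_{\Lambda_k(v),\Delta}(v)$ is within $r_k$ of $\gamma_k(X)$ in total variation. Then (3) gives
$$\|m_v-\gamma_k(X)\|_{TV}\le r_k.\tag{10}$$
So $m_v$ is a uniform limit of finitary functions of $A'$, and is finitary.

Let $F$ be the distribution function of $\gamma_k(x^-)$, and put
$$\delta_v=r_k+\sum_{u:\,x_u^-\ne x^+_u}\rho(v^{-1}u).$$
At the points $0,\dots,q-2$, let $\lambda_v^-$ have distribution function $\min(F+\delta_v,1)$, and let $\lambda_v^+$ have distribution function $\max(F-\delta_v,0)$.

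If $x^-\le X\le x^+$, then (1) and (10) give $\lambda^-_v\preceq m_v\preceq\lambda^+_v$. By induction on the round, $\xi^{k,-}\le X\le\xi^{k,+}$ on $D_1$.

Put $a^k_v=\mathbb P(\xi^{k,-}_v\ne\xi_v^{k,+}\mid A)$. The two quantile maps differ on a set of length at most $2q\delta_v$. Hence
$$a_v^k\le2q\Big(r_k+\sum_{u\in D_1\setminus\{v\}}\rho(v^{-1}u)\big(a_u^k+\mathbf 1_{c_k(u)=c_k(v)}\big)\Big).$$
Let $a=\sup_{v\in D_1}\limsup_ka_v^k\le1$. Since $\rho$ is summable, we may pass the limit superior inside the sum. Since $D_1$ is $K'$-separated, this gives $a\le a/2$. Thus $a=0$ almost surely, and Proposition 9 applies. ∎

## 6. Removing the auxiliary randomness

It remains to eliminate $Y$ and the small factor $B_s$. All the models in Theorems 1 and 2 have the following property.

**(F)** $X$ has full support. There are a site $o\in\mathbb V_e$, a finite set $F\not\ni o$, a pattern $a\in S^F$ and a law $\nu$ such that, almost surely on $\{X_F=a\}$, the conditional law of $X_o$ given all other spins is $\nu$.

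For finite-range Markov random fields of full support, this is immediate. For the random-cluster model, let $a$ close all other edges at one endpoint of $o$. Then $o$ is open with conditional probability $p/(p+w(1-p))$ in every large finite volume, and hence in the limit. Full support holds because all single-edge conditional probabilities lie between this number and $p$.

**Lemma 12.** *There are a finite symmetric set $K\ni e$ and a pattern $b$ on $\Omega=(K\times I)\setminus\{o\}$, extending $a$, with the following property. In every configuration $x$, the set of occurrences*
$$\{g:\ x_{gu}=b_u\text{ for all }u\in\Omega\}$$
*is $K$-separated.*

*Proof.* Write $o=(e,i_0)$, and choose a finite set $K_0\ni e$ with $F\subset K_0\times I$. Let $J\supset K_0$ be a large finite symmetric set, and put $K=J^2$. Extend $a$ to $\Omega$ by independent uniform symbols.

Fix $z=jj'\in K\setminus\{e\}$, with $j,j'\in J$. For $g\in jJ$, both $g$ and $z^{-1}g$ lie in $K$. Among the pairs $\{g,z^{-1}g\}$ we can choose at least $n=(|J|-2|K_0|)/3$ that are disjoint and avoid $K_0$.

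If $b$ can occur at both $e$ and $z$, then $b_{(g,i_0)}=b_{(z^{-1}g,i_0)}$ for all the chosen pairs. This has probability at most $2^{-n}$. There are at most $|J|^2$ values of $z$, and $|J|^22^{-n}<1$ when $J$ is large. So a suitable $b$ exists. ∎

**Proof of Theorems 1 and 2.** By reversing the order of the spins, it suffices in Theorem 1 to treat $\mu^+$. Read $\rhd$ measurably for Theorem 1(a), and finitarily otherwise. In the monotone case put $K'=\{e\}$.

**Step 1: split off a Bernoulli factor.** Call $go$ a *hole* if $b$ occurs at $g$. By Lemma 12, no hole lies in the window $g\Omega$ of any occurrence. So changing spins at holes destroys no occurrence. It creates none either: a new occurrence would coexist with all the old ones, so its window would contain no old hole and would not have changed.

Let $W$ be $X$ with all holes blanked. The event that $o$ is a hole is determined by the other spins, and it implies $X_F=a$. On this event, $W$ and the spins at the other holes carry the same information as $X$ off $o$. By (F), the spins at the holes are therefore i.i.d. with law $\nu$ given $W$. Full support implies
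$$h:=\mathbb P(o\text{ is a hole})\,H(\nu)>0.$$

Proposition 10 or 11, with $D_0=\emptyset$ and $D_1=\mathbb V$, shows that $X$ is a factor of an i.i.d. process. So $W$ is mixing and non-constant, and hence a base. Lemma 5 gives
$$X\cong W\times B_h.\tag{11}$$

**Step 2: pay for $Y$.** Take $Y$ independent of $X$, with $0<H(Y_e)<h/|K\cup K'|$. By (Col), $Y$ has a $(K\cup K')$-separated finitary factor $D\subset\Gamma$ of density $\alpha\ge1/|K\cup K'|$. Thus
$$\varepsilon:=\alpha h-H(Y_e)>0.$$
Put
$$D_0=\mathbb V\setminus Do,\qquad D_1=\{go:\ g\in D,\ go\text{ is not a hole}\},$$
and let $W'=\big(Y,\,X|(D_0\cup D_1)\big)$. In $W'$, only the holes in $Do$ are blank.

The set of all holes can be recovered locally from $W'$, by filling its blanks arbitrarily. So $W'$ is equivalent to $(W,Y)$ together with the spins at the holes outside $Do$. Lemma 5, over the base $W\times Y$, gives
$$W'\cong W\times Y\times B_{(1-\alpha)h}.$$
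In (11) we may take $B_h=Y\times B_{(1-\alpha)h}\times B_\varepsilon$, since the entropies agree. Hence
$$X\cong W'\times B_\varepsilon.\tag{12}$$

**Step 3: conclude.** For $g\in D$, the window $g\Omega$ lies in $D_0$, because $D$ is $K$-separated. So $D_1$ is a finitary factor of $(Y,X|D_0)$. In the setting of Theorem 2 it is also $K'$-separated.

Apply Proposition 10 or 11 twice: first to adjoin $X|D_0$ to $Y$, and then to adjoin $X|D_1$. This gives
$$W'\rhd(Y,X|D_0)\rhd Y.$$
So $W'\times B_s$ is isomorphic to $Y\times B_t$ for some $s\le\varepsilon$ and $t<\infty$. By (12), $X$ is isomorphic to
$$Y\times B_t\times B_{\varepsilon-s},$$
which is a finite-valued i.i.d. process. In Theorems 1(b) and 2, every isomorphism used is finitary. ∎
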